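# A sixth moment bound and quantitative non-vanishing for symmetric cube $L$-functions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Hoffstein, Jung and Lee [HJL] proved that $L(\frac12,\mathrm{sym}^3\phi)\ne0$ for infinitely many Maass–Hecke cusp forms $\phi$ of level 3 over $\mathbb Q(\sqrt{-3})$. I know of no quantitative version, and of no analogue for other imaginary quadratic fields.

For $\mathrm{SL}_2(\mathbb Z)$, Huang and Södergren [HS] recently evaluated the first moment. Combining it with a tenth moment estimate of Huang and Li [HuL], they obtained $\gg T^{10/9-\epsilon}$ forms with spectral parameter at most $T$ and non-zero central value.

We improve both results.

**Theorem 1.** *Let $K$ be any imaginary quadratic field and let $T$ be large. There are $\gg_{K,\epsilon}T^{27/25-\epsilon}$ cuspidal representations $\pi$ of $\mathrm{PGL}_2(\mathbb A_K)$, spherical at every place and with Laplace eigenvalue at most $1+4T^2$, such that $L(\frac12,\mathrm{sym}^3\pi)\neq0$.*

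For $K=\mathbb Q(\sqrt{-3})$ these are Maass–Hecke forms of level one, so Theorem 1 contains the main theorem of [HJL].

**Theorem 2.** *For large $T$ there are $\gg_\epsilon T^{6/5-\epsilon}$ Hecke–Maass cusp forms $f$ for $\mathrm{SL}_2(\mathbb Z)$ with $t_f\le T$ and $L(\frac12,\mathrm{sym}^3f)\ne0$.*

Let $D$ be $1$ or a negative fundamental discriminant. Put $q=|D|$ and $\chi=(\frac D\cdot)$, and define $\kappa\in\{0,1\}$ by $\chi(-1)=(-1)^\kappa$. Let $\mathcal B_D$ be the set of Maass newforms of weight $\kappa$, level $q$ and character $\chi$. Write $\Pi_f=\mathrm{sym}^3\pi_f$ and $L_f(s)=L(s,\Pi_f)$. The main new tool is the following bound.

**Theorem 3.** *Let $\mathcal F(T)$ be the set of distinct $\Pi_f$ with $f\in\mathcal B_D$ non-dihedral and $0<t_f\le T$. Then*
$$\sum_{\Pi\in\mathcal F(T)}|L(\tfrac12,\Pi)|^6\ll_{D,\epsilon}T^{6+\epsilon}.$$

To prove it we descend $\Pi$ to $\mathrm{GSp}_4$. There, by an integral of Bump [Bu], a product of three $L$-values is the period of a cusp form against an Eisenstein series on $\mathrm{GL}_4$. We bound the restriction of this series by the averaging method of Bernstein and Reznikov [BR]. The treatment of the cusp and of the Kirillov model uses ideas from [MV] and [N].

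Theorem 1 also rests on a simple observation. For $D<0$, the base change of $f$ to $\mathbb Q(\sqrt D)$ has level one, and its symmetric cube central value is $|L_f(\frac12)|^2$. So a first moment over $\mathcal B_D$ suffices. We compute it by the double Poisson summation of [HS].

The exponent in Theorem 1 is smaller than $6/5$ only because $f\mapsto\Pi_f$ is not known to have small fibres (see §4).

Implied constants may depend on $D$ and on the small parameters $\epsilon,\eta,\delta$. We write $A\lll B$ for $A\ll T^{O(\eta)}B$. "Negligible" means $O(T^{-A})$ for every $A$.

## 2. The first moment

### 2.1. Standard facts

By [KS, Ki], $\Pi_f$ is automorphic. If $f$ is non-dihedral and $t_f>0$, then $\Pi_f$ is cuspidal with no quadratic self-twist, and $\mathrm{sym}^4\pi_f$ is cuspidal. (Tetrahedral and octahedral forms have $t_f=0$.)

At $p\nmid q$ the Satake parameters of $f$ are $\chi(p)^{1/2}\alpha^{\pm1}$, with $|\alpha|^{\pm1}\le p^{7/64}$. At $p\mid q$ we have $\pi_{f,p}=\mu\boxplus\mu^{-1}\chi_p$, where $\mu$ is unramified and unitary and $\mu(p)=\lambda_f(p)$. Hence
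$$\Pi_{f,p}=\mu^3\boxplus\mu\chi_p\boxplus\mu^{-1}\boxplus\mu^{-3}\chi_p.\tag{1}$$
The family is stable under $f\mapsto\bar f=f\otimes\chi$, which conjugates the Hecke eigenvalues.

The covariants of a binary cubic have four generators, of (degree, order) $(1,3),(2,2),(3,3),(4,0)$. The monomials containing the third generator at most once form a basis. This decomposes $\mathrm{Sym}^k(\mathrm{Sym}^3)$, and with (1) gives
$$L_f(s)=\zeta^{(q)}(4s)\sum_{m\mid q^\infty}\ \sum_{\ell\text{ squarefull}}\ \sum_{n\ge1}\frac{\chi(\ell)\overline{\lambda_f(m)}\lambda_f(\ell n^3)}{(m\ell n)^s}.\tag{2}$$

Let $\phi$ be even, entire and rapidly decaying in horizontal strips. The Kuznetsov formula [BM, DFI] reads
$$\sum_fw_f\phi(t_f)\overline{\lambda_f(m)}\lambda_f(n)+\mathrm{Eis}=\delta_{mn}\int_{\mathbb R}\phi\rho\,dt+\sum_{q\mid c}\frac{S_\chi(m,n;c)}c\,\mathcal H\Big(\frac{\sqrt{mn}}c\Big).\tag{3}$$
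Its ingredients are as follows.

- $\rho(t)=t\tanh(\pi t)^{1-2\kappa}$, and $w_f=(2+|t_f|)^{o(1)}$ by [DFI, HL].
- $\mathcal H(x)$ is a constant multiple of $\int J_{2it}(4\pi x)\phi(t)\,t\,dt/\cosh\pi t$, with $\sinh$ in place of $\cosh$ if $\kappa=1$.
- Eis is the analogous integral over $t$ for the coefficients $\sum_{ab=n}\chi_1(a)\chi_2(b)(a/b)^{it}$, where $\chi=\chi_1\chi_2$ with coprime conductors. Its weights are non-negative and $\ll(2+|t|)^\epsilon$.

We use Weil's bound $S_\chi(m,n;c)\ll c^{1/2+\epsilon}(m,n,c)^{1/2}$ [KL, Theorem 9.2].

For $T^\eta\le M\le T^{1-\eta}$ and fixed $j\geq 0$, put
$$\phi_j(t)=\Big(\frac{t-T}M\Big)^je^{-(t-T)^2/M^2}+(t\mapsto-t).$$

**Lemma 4.** *Let $\phi=\phi_j$.*

1. *If $x\le T^{1-\eta/2}M$, then $\mathcal H(x)\ll T^{-A}x^{2/3}$.*
2. *For all $x$, $\mathcal H(x)\ll TMx^{-1/2}+T^{-A}$.*
3. *If $M=T^{1-\eta}$ and $x\gg T^{2-2\eta}$, then $\mathcal H(x)=T^2x^{-1/2}\sum_\pm e(\pm2x)\mathcal H_\pm(x)+O(T^{-A})$, where $x^i\mathcal H_\pm^{(i)}(x)\ll T^{O(\eta)(i+1)}$.*

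*Proof.* By the Mehler–Sonine formula, $\mathcal H$ is a linear combination of the integrals $\int e(\pm2x\cosh u)k(u)\,du$, where $k(u)=\int\phi(t)\rho(t)\cos(2tu)\,dt$. We have $k(u)=TM\sum_\pm e^{\pm2iTu}k_\pm(Mu)$ with $k_\pm$ bounded in Schwartz space. So we may truncate smoothly to $|u|\ll T^{\eta/4}/M$.

The second derivative test gives part 2. In the range of part 1 the phase has derivative $\asymp T$, so integration by parts shows that $\mathcal H$ is negligible. Moving the defining integral to $\Im t=-3/8$ gives $\mathcal H(x)\ll T^{O(1)}x^{3/4}$ for $x\le1$. These two bounds give part 1.

For part 3, put $v=\sinh(u/2)$. The integral becomes $e(\pm2x)\int e(\pm4xv^2)g(v)\,dv$, where $\hat g(\xi)\ll T^{1+\eta}(1+|\xi|/T)^{-A}$. By Plancherel, the last integral is a constant times $x^{-1/2}\int\hat g(\xi)e(\mp\xi^2/16x)\,d\xi$. Now differentiate under the integral sign. ∎

### 2.2. A complete sum

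**Lemma 5.** *Let $p>3$, let $\psi$ be a non-trivial additive character of $\mathbb F_p$, and let $k\in\mathbb F_p$. Then*
$$\sum_{y\ne0}\sum_{r,h}\psi(y+r^3/y+3hr-h^3+kh)\ll p^{3/2}.$$

*Proof.* We have $\sum_{y\neq0}\psi(y+r^3/y)=\sum_{u\ne0}\psi(ru+r^2/u)-p\,1_{r=0}$. The last term contributes $O(p^{3/2})$ by Weil's bound.

Let $\mathfrak g$ be the quadratic Gauss sum. Sum the remaining part over $r$ and use the identity $u(u+3h)^2+4h^3=(u+h)^2(u+4h)$. With $z=u+h$ we get
$$\mathfrak g\sum_{u,z}\Big(\frac up\Big)\psi\big(-z^3+kz+u(\tfrac34z^2-k)\big)=\mathfrak g^2\sum_z\Big(\frac{3z^2-4k}p\Big)\psi(-z^3+kz).$$
This is $O(p^{3/2})$, again by Weil's bound. ∎

### 2.3. The asymptotic formula

**Proposition 6.** *Let $M=T^{1-\eta}$. Suppose that $b=1$, or that $D=1$ and $b\le T^\eta$. Then*
$$\sum_{f\in\mathcal B_D}w_f\phi_0(t_f)\lambda_f(b)L_f(\tfrac12)=(c_D+o(1))\,g(b)\,TM+O(T^{3/2+O(\eta)}).$$
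*Here $c_D\ne0$, and $g(b)=\sum_{\ell n^3=b}(\ell n)^{-1/2}$ with $\ell$ squarefull.*

*Proof.* Only forms with $|t_f-T|\le T^{1-\eta/2}$ matter. By the residue theorem,
$$L_f(\tfrac12)=\frac1{2\pi i}\int_{(2)}\big(L_f(\tfrac12+s)T^{2s}+L_f(\tfrac12-s)T^{-2s}\big)e^{s^2}\frac{ds}s.$$

By (1), $\Pi_f$ has conductor $q^2$, and its finite root number is a fixed sign times $\overline{\lambda_f(q)}^2$. Each of the four archimedean gamma factors has the form $(2\pi)^{-w}\Gamma(w)(e^{i\pi w/2}\pm e^{-i\pi w/2})$. In each factor one exponential dominates, and the product of the dominant signs is $(-1)^\kappa$. Hence, for $|s|\le T/3$,
$$L_f(\tfrac12-s)=\varepsilon_D\overline{\lambda_f(q)}^2\gamma(s,t_f)L_{\bar f}(\tfrac12+s)\,(1+O(e^{-T})),$$
$$\gamma(s,t)=q^{2s}(2\pi)^{-2-4s}e^{4\pi t}\prod_{a=\pm1,\pm3}\Gamma(\tfrac12+s+iat).$$
Here $|\varepsilon_D|=1$ and $\varepsilon_1=1$.

Expand $T^{-4s}\gamma(s,t)=\sum_j\gamma_j(s)((t-T)/T)^j$. By Stirling's formula, $\gamma_j(s)\ll e^{O(|s|)}$ in vertical strips within $\Re s\ge-1/4$, and $\gamma_0(0)=1+o(1)$. A bounded number of terms gives a total error $O(1)$.

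Inserting (2), we reduce to the sums
$$\sum_{m,\ell,n}\frac{\chi(\ell)}{\sqrt{m\ell n}}V\Big(\frac{m\ell n}{T^2}\Big)\sum_fw_f\phi_j(t_f)\,a_f,\qquad a_f=\overline{\lambda_f(bm)}\lambda_f(\ell n^3)\ \text{ or }\ \lambda_f(bm)\overline{\lambda_f(q^2\ell n^3)}.$$
The first type occurs only with $j=0$. The second type carries the factor $\varepsilon_D(M/T)^j$. The weights satisfy $y^iV^{(i)}(y)\ll(1+y)^{-A}$ and $V(y)=V(0)+O(y^{1/8})$. For $j=0$ we have $V(0)=\zeta^{(q)}(2)+o(1)$. Now apply (3).

*Diagonal terms.* These give the stated main term, with $c_D=2\sqrt\pi\,\zeta(2)(1+\varepsilon_D/q)\ne0$.

*Eisenstein terms.* For Eisenstein coefficients, (2) is a product of four Dirichlet $L$-functions with shifts $\pm it,\pm3it$. Move the $s$-integral to $\Re s=\eta$. For $|t|\asymp T$ the poles contribute negligibly, because of the factor $e^{s^2}$. The fourth moment of Dirichlet $L$-functions then bounds these terms by $\lll T$.

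*Kloosterman terms.* Truncate at $m\ell n\le T^{2+\eta}$ and split the $n$-sum dyadically. Rename $bm$ as $m$, let $l\in\{\ell,q^2\ell\}$, and put $\Lambda=ml$. Since $\sum_m\sum_\ell\ell^{-1/2}\lll1$, it suffices to prove
$$\Sigma:=\sum_n\frac{W(n/N)}{\sqrt n}\sum_{q\mid c}\frac{S_\chi(m,ln^3;c)}c\,\mathcal H\Big(\frac{\sqrt{\Lambda n^3}}c\Big)\lll m^{1/2}T^{3/2}$$
when $\Lambda N\lll T^2$. Here $W$ is supported on $[1,2]$ and has bounded derivatives.

By Lemma 4 we may assume $c\ll C:=\sqrt{\Lambda N^3}/T^{2-2\eta}$. Put $R=\sqrt{\Lambda N}$, and note that $\Lambda C\lll R$.

Insert Lemma 4(3) and apply Poisson summation to $n$ modulo $c$. The phase $(\pm2\sqrt\Lambda y^{3/2}-hy)/c$ has a stationary point only if $\pm h\asymp R$. That point is $y=h^2/9\Lambda$, and the critical value is $-h^3/27\Lambda c$. Stationary phase [KPY] gives, up to a negligible error,
$$\Sigma\lll\frac{T^2}{N\sqrt\Lambda}\sum_{c\ll C}\frac1c\Big|\sum_hA_c(h)W_c(h/R)\Big|,$$
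$$A_c(h)=e\Big(\frac{-h^3}{27\Lambda c}\Big)\sum_{r\bmod c}S_\chi(m,lr^3;c)\,e\Big(\frac{hr}c\Big).$$
Here $W_c$ is supported on $|y|\asymp1$, and $W_c^{(i)}\ll T^{O(\eta)i}$.

Write $c=c_0c_1$, where $c_1$ is the product of the primes $p\,\|\,c$ with $p\nmid6q\Lambda$. By the Chinese remainder theorem, $A_c=A'A''$, where $A'$ has period $27\Lambda c_0$ and $A''$ has period $c_1$. Cauchy–Schwarz, Parseval and Weil's bound give
$$\sum_{a\bmod27\Lambda c_0}|A'(a)|\lll\Lambda m^{1/2}c_0^2.$$
The complete Fourier transform of $A''$ is a product, over $p\mid c_1$, of sums
$$\sum_{x\ne0}\sum_{r,h}\psi\big(m/x+lxr^3+hr-h^3/27\Lambda+kh\big).$$
Substituting $x=m\Lambda/y$, $r\mapsto r/\Lambda$ and $h\mapsto3h$ turns each of these into a sum as in Lemma 5. So the transform is $\lll c_1^{3/2}$.

Split $h$ into classes modulo $27\Lambda c_0$ and apply Poisson summation modulo $c_1$. This gives
$$\sum_hA_c(h)W_c(h/R)\lll\Lambda m^{1/2}c_0^2c_1^{3/2}\Big(1+\frac R{\Lambda c}\Big)\lll m^{1/2}R\,c\,c_1^{-1/2}.$$
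Each $c_0$ is a squarefull number times a divisor of $6q\Lambda$, so $\sum_{c\ll C}c_1^{-1/2}\lll C^{1/2}$. Therefore
$$\Sigma\lll m^{1/2}T^2(C/N)^{1/2}\lll m^{1/2}T(\Lambda N)^{1/4}\lll m^{1/2}T^{3/2}.\qquad∎$$

## 3. The sixth moment

### 3.1. Notation

Let $G=\mathrm{GL}_4$. Let $H=\mathrm{GSp}_4\subset G$ be defined by $J=\mathrm{antidiag}(1,1,-1,-1)$, with similitude character $\nu$. Write $Z$ for the centre, $B$ for the upper Borel subgroup and $N$ for its unipotent radical. The standard parabolics of $G$ are $P_{13},P_{22},\dots$, and a subscript $H$ denotes intersection with $H$. The upper unipotent and mirabolic subgroups of $\mathrm{GL}_n$ are $N_n$ and $\mathcal P_n$. Put $[H]=Z(\mathbb A)H(\mathbb Q)\backslash H(\mathbb A)$.

Let $Z_0=\{1+xE_{14}\}$, $Q=H\cap P_{13}$, and $m(b)=\mathrm{diag}(\det b,b,1)$ for $b\in \mathrm{GL}_2$. Then $P_{13}\backslash G=Q\backslash H$. The lower right $3\times3$ block identifies $Q/ZZ_0$ with $\mathcal P_3$, and $N_H/Z_0$ with $N_3$. For the standard additive character $\psi$, put $\psi(n)=\psi(n_{23}+n_{34})$. This is a generic character of $N_H$.

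We use two facts about unitary principal series of $\mathrm{GL}_n$ over a local field.

- **(K1)** The Jacquet integral, restricted to $\mathrm{GL}_{n-1}$, is an isometry into $L^2(N_{n-1}\backslash \mathrm{GL}_{n-1},\psi)$, for measures independent of the representation [FLO, Appendix A].
- **(K2)** In this Kirillov model, $C_c^\infty(N_{n-1}\backslash \mathrm{GL}_{n-1},\psi)$ embeds continuously in the smooth vectors (Gelfand–Kazhdan; see [J] for the archimedean case).

Let $\Pi=\Pi_f\in\mathcal F(T)$. Since $\wedge^2\Pi\otimes\chi=1\boxplus\mathrm{sym}^4\pi_f$, the twisted exterior square $L$-function has a pole at $s=1$. Hence $\Pi$ is the transfer, at every place, of a globally generic cuspidal representation $\sigma$ of $H(\mathbb A)$ with central character $\chi$. The transfer is realised by the theta lift to $\mathrm{GSO}(3,3)$ [GT, §12; AS].

Let $S=\{\infty\}\cup\{p\mid q\}$. At the places of $S$, $\sigma$ is an irreducible unitary principal series. For $u\in\sigma_S$ and the long Weyl element $w_0$, put
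$$\|u\|^2=\int_{N_H}|u(w_0n)|^2dn,\qquad\mathcal J(u)=\int_{N_H}u(w_0n)\bar\psi(n)\,dn,$$
the second integral being analytically continued. Let $u\mapsto\varphi_u$ be an equivariant isometry onto the forms in $\sigma$ that are spherical outside $S$. For some $\beta\ne0$, the Whittaker function of $\varphi_u$ on $H(\mathbb Q_S)$ is $\beta\mathcal J(hu)$.

### 3.2. The size of $\beta$

The next lemma is a case of the Lapid–Mao formula. Furusawa and Morimoto [FM] prove that formula for tempered representations. Since $\sigma$ is not known to be tempered, we give a proof. Like theirs, it uses the theta correspondence.

**Lemma 7.** *With $c>0$ depending only on $S$,*
$$|\beta|^2=c\,\frac{L^S(1,\mathrm{sym}^4f)}{\mathrm{Res}_{s=1}L^S(s,\Pi\times\tilde\Pi)}\gg T^{-\epsilon}.$$

*Proof.* Below, $c$ denotes various positive constants depending only on $S$.

*Step 1: a local identity.* Let $u$ be supported in the open Bruhat cell. The function $p\mapsto|\det p|^{-1/2}\int_{Z_0}u(w_0zp)\,dz$ on $\mathcal P_3$ is the restriction of a vector in a unitary principal series of $\mathrm{GL}_3$, induced from the lower Borel subgroup. Its Whittaker function at $\mathrm{diag}(b,1)$ is $|\det b|^{-1/2}\mathcal J(m(b)u)$. So (K1) gives
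$$\int_{N_2\backslash \mathrm{GL}_2}|\mathcal J(m(b)u)|^2\frac{db}{|\det b|}=\int_{Z_0}\langle zu,u\rangle\,dz.\tag{4}$$
Fix such a $u$ with $\mathcal J(u)\ne0$.

*Step 2: the norm of a theta lift.* Realise the Weil representation $\omega$ on functions $\Xi$ of $3\times4$ matrices $x$. The Siegel unipotent radical of $\mathrm{GSO}(3,3)$ acts by the character attached to the Gram matrix $xJ\,{}^tx$. Modulo the centre, the Siegel parabolic is $\mathcal P_4$. For $a$ in its Levi subgroup $\mathrm{GL}_3$, and $h\in H$ with $\nu(h)=\det a$, the pair $(h,a)$ acts by $\Xi(x)\mapsto|\det a|\,\Xi(a^{-1}xh)$.

Outside $S$, let $\Xi$ be the indicator of the integral matrices. Let $\Xi_S\geq 0$ be a bump function supported very close to $x_0=(0\mid1_3)$. Let $\Phi$ be the theta lift of $\varphi_u$ with respect to $\Xi$. The Rallis inner product formula for cuspidal lifts [GQT] gives
$$\|\Phi\|^2=c\,L^S(1,\mathrm{sym}^4f)\,\mathcal Z,\qquad\mathcal Z=\int_{\mathrm{Sp}_4(\mathbb Q_S)}\langle\omega(g)\Xi_S,\Xi_S\rangle\langle gu,u\rangle\,dg.\tag{5}$$

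That formula is stated for $\mathrm{Sp}_4\times \mathrm O(3,3)$. It applies here for three reasons.

- It applies to each constituent of $\sigma|_{\mathrm{Sp}_4}$, and the cross terms vanish by Howe duality.
- The norms over $\mathrm O(3,3)$ and $\mathrm{SO}(3,3)$ agree up to a constant. Indeed the sign character does not occur locally in $\omega\otimes\bar\omega$ [SZ], so an $\mathrm{SO}$-invariant form on it is $\mathrm O$-invariant.
- The norms over the isometry and similitude groups agree up to a constant. To see this, expand in quadratic characters of the similitude factor and use that $\Pi$ has no quadratic self-twist.

*Step 3: the Whittaker function of $\Phi$.* Integrating over the Siegel radical leaves the rational $x$ with the same Gram matrix as $x_0$. Those with zero third row are killed by the integration over $N_3$. The others form one $\mathrm{Sp}_4(\mathbb Q)$-orbit, with stabiliser $Z_0$. Since $N_3x_0=x_0N_H$, we obtain, for $a\in \mathrm{GL}_3(\mathbb Q_S)$,
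$$W_\Phi(a)=\beta|\det a|\int_{Z_0\backslash\{\nu(h)=\det a\}}\mathcal J(hu)\,\Xi_S(a^{-1}x_0h)\,dh.$$
The factors outside $S$ equal 1. There, integrality of $x_0h$ and the support of the spherical Whittaker function force $h\in Z_0\,\mathrm{Sp}_4(\mathbb Z_p)$.

Only cosets in $\mathcal P_3\backslash \mathrm{GL}_3$ near the identity contribute. For $a$ near 1, put $u_a=|\det a|\int\Xi_S(a^{-1}x_0h)\,hu\,dh$, using representatives $h$ near 1. This vector is supported in the open cell, and $W_\Phi(\mathrm{diag}(b,1)a)=\beta\mathcal J(m(b)u_a)$. By (4),
$$\int_{N_3\backslash \mathrm{GL}_3(\mathbb Q_S)}|W_\Phi|^2=|\beta|^2\int_{\mathcal P_3\backslash \mathrm{GL}_3}\int_{Z_0}\langle zu_a,u_a\rangle\,dz\,da=c|\beta|^2\mathcal Z.$$
For the last equality, put $x=a^{-1}x_0h$. The measure $|\det a|^2dh\,da$ is a multiple of $dx$, because both transform in the same way under a group acting transitively on the matrices of rank 3. Since $W_\Phi(1)\ne0$, we have $\mathcal Z\ne0$.

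By Rankin–Selberg theory on $\mathrm{GL}_4$, $\|\Phi\|^2$ equals $c\,\mathrm{Res}_{s=1}L^S(s,\Pi\times\tilde\Pi)$ times the left side. Comparing with (5) proves the formula.

*Step 4: the lower bound.* The residue is $\ll T^\epsilon$ by [Li]. Apply [RW, Theorem B] to $f$ if $D=1$, and to its self-dual base change to $\mathbb Q(\sqrt D)$ otherwise. It shows that
$$L(s,\mathrm{Ad}f\times\mathrm{Ad}f)=\zeta(s)L(s,\mathrm{Ad}f)L(s,\mathrm{sym}^4f)$$
has no Siegel zero. So its residue is $\gg1/\log T$ by [HL, Proposition 1.1]. Since $L(1,\mathrm{Ad}f)\ll T^\epsilon$, the bound follows. ∎

### 3.3. The period

Fix $z\in(i\mathbb R)^3$ with $z_i\ne\pm z_j$ for $i\neq j$. Until §3.6, constants may depend on $z$. Put
$$s_0=\tfrac12(z_1+z_2+z_3),\qquad\tau=\boxplus_{i=1}^3|\cdot|^{z_i-s_0},\qquad I=\mathrm{Ind}_{P_{13}}^G(\chi|\cdot|^{s_0}\otimes\tau).$$
For a local vector $v$ of $I$, let $W_v(g)$ be the $\bar\psi$-Whittaker functional of $\tau$ applied to $v(g)$. By (K1) and $P_{13}\backslash G=Q\backslash H$,
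$$\|v\|^2=\int_{ZN_H\backslash H}|W_v|^2.\tag{6}$$
By (K2), every smooth $(\chi,\bar\psi)$-equivariant function on $H$ with compact support modulo $ZN_H$ equals $W_v|_H$ for some smooth $v$.

We now fix vectors at the finite places, and an auxiliary prime $p_0\nmid q$.

**At $p\mid q$.** Let $u_p$ be supported in the open cell, with $n\mapsto u_p(w_0n)$ the indicator of $N_H(\mathbb Z_p)$. Then $\mathcal J(u_p)=\|u_p\|=1$. By (1), $u_p$ is fixed by a small compact open subgroup $U_p$ independent of $f$. Choose $v_p$ so that $W_{v_p}|_H$ is supported on $ZN_HU_p$ and equals 1 on $U_p$.

**At $p\nmid qp_0$.** Take the spherical vector $v_p^\circ$.

**At $p=p_0$.** Let $(P,d_P)$ be $(P_{22},\mathrm{diag}(p,p,1,1))$ or $(P_{121},\mathrm{diag}(p,1,1,p^{-1}))$. The constant term along $P$ of an Eisenstein series from $I$ is a finite sum of functions $\Psi$ satisfying
$$\Psi(d_Pg)=\lambda\,\delta_{P_H}^{1/2}(d_P)\Psi(g).$$
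Here $\lambda$ lies in a fixed finite set, and $|\lambda|=(\delta_P/\delta_{P_H})^{1/2}(d_P)$. This equals $p^{-1/2}$ in the first case and $p^{-1}$ in the second.

Let $\mathcal T$ be the element of the spherical Hecke algebra of $H(\mathbb Q_p)$ with Satake transform $\prod_P\prod_\lambda\prod_d([d]-\lambda)$, where $d$ runs over the Weyl orbit of $d_P$. Put $v_p=\mathcal Tv_p^\circ$.

For smooth $v\in I_\infty$, let $E(v)$ be the Eisenstein series of $v\otimes\bigotimes_pv_p$. It is right invariant under a fixed principal congruence subgroup $\mathbf K'\subset G(\hat{\mathbb Z})$.

The operator $\mathcal T$ acts on each $\Psi$ through its image in the Hecke algebra of the Levi subgroup of $P_H$. That image is divisible by $[d_P]-\lambda$. Hence the constant terms $E_P$ of $E(v)$ satisfy
$$E_P(g)=0\quad\text{if }g_{p_0}\in N(\mathbb Q_{p_0})H(\mathbb Q_{p_0})\mathbf K'_{p_0},\qquad P\in\{P_{22},P_{121}\}.\tag{7}$$
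On $\sigma$ and its contragredient, the values of $[d]$ have modulus at least $p^{-21/64}$ in the first case and at least $p^{-28/64}$ in the second. So $\mathcal T$ acts on them by scalars of modulus $\asymp1$.

**Lemma 8.** *Let $u=u_\infty\otimes\bigotimes_{p\mid q}u_p$, and suppose that $W_v|_{H(\mathbb R)}$ has compact support modulo $ZN_H$. Then*
$$\Big|\int_{[H]}\varphi_uE(v)\Big|\asymp|\beta|\prod_{i=1}^3|L(\tfrac12+z_i,\Pi\otimes\chi)|\ \Big|\int_{ZN_H\backslash H(\mathbb R)}\mathcal J(hu_\infty)W_v(h)\,dh\Big|.$$

*Proof.* Move $\mathcal T$ onto $\varphi_u$. Multiply the section by $\delta_{P_{13}}^s$ with $\Re s$ large; this shifts all the $z_i$ equally. Then unfold over $Q(\mathbb Q)\backslash H(\mathbb Q)$.

The section is left $Z_0(\mathbb A)$-invariant. The $Z_0$-constant term of $\varphi_u$ is cuspidal on $\mathcal P_3$, so it equals $\sum_{\gamma\in N_2(\mathbb Q)\backslash \mathrm{GL}_2(\mathbb Q)}W_{\varphi_u}(m(\gamma)h)$. Unfolding this sum gives the product of the local integrals $\int_{ZN_H\backslash H}W_\varphi W_v$. It is multiplied by the non-zero constant $\prod_{i<j}\zeta^S(1+z_i-z_j)^{-1}$ from the Whittaker coefficient of $\tau$.

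At $p\notin S$ put $y_i=\chi(p)p^{-1/2-z_i}$, and let $A_p$ be the Satake matrix of $\sigma$. The Casselman–Shalika formula and the symplectic Cauchy identity evaluate the local integral as
$$\sum_{\lambda_1\ge\lambda_2\ge0}\mathrm{sp}_\lambda(A_p)s_\lambda(y_1,y_2,y_3)=\frac{\prod_{i<j}(1-\chi(p)y_iy_j)}{\prod_i\det(1-y_iA_p)}.$$
The integrals at the places of $S$ are entire in $s$, so we may continue to $s=0$. There the numerators give $\prod_{i<j}L^S(1+z_i+z_j,\chi)^{-1}\ne0$. The integrals at $p\mid q$ are positive constants, and the omitted Euler factors have modulus $\asymp1$. ∎

### 3.4. Archimedean test vectors

Fix a large integer $d$. On $I_\infty$ define the Hermitian form
$$\mathcal S(v)=\sum_{|X|\le d}T^{-2|X|}\|Xv\|^2,$$
where $X$ runs over words in the $E_{ij}$ and $|X|$ is the length. For $g$ in a fixed compact subset of $G(\mathbb R)$, we have $\mathcal S(gv)\asymp\mathcal S(v)$ uniformly in $T$.

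**Lemma 9.** *There are $\gg T^4$ orthonormal vectors $u\in\sigma_\infty$ with the following property. For each of them there is a non-zero $v$, as in Lemma 8, with*
$$\Big|\int_{ZN_H\backslash H(\mathbb R)}\mathcal J(hu)W_v(h)\,dh\Big|^2\gg T^{-4}\mathcal S(v).$$

*Proof.* Let $a_T=\mathrm{diag}(T^{3/2},T^{1/2},T^{-1/2},T^{-3/2})$ and $\delta_T=\delta_{B_H}(a_T)$. Define $u$ on the open cell by $u(w_0\exp X)=T^2u_0(TX)$. Here $u_0\ge0$ is a fixed bump function of $L^2$-norm one, supported in a small ball of radius $c$.

Let $k$ lie in a small fixed neighbourhood $\mathcal U$ of $1$ in $H(\mathbb R)$. We have
$$|\mathcal J(a_Tku)|=\delta_T^{1/2}\Big|\int_{N_H}u(w_0nk)\,\bar\psi\big(T(n_{23}+n_{34})\big)\,dn\Big|.$$
The support of the integrand has diameter $O(c/T)$, and the parameters of $\sigma_\infty$ are $O(T)$. So the argument of the integrand varies by $O(c)$. For small $c$, and words $X$ in $\mathrm{Lie}\,H$, we get
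$$|\mathcal J(a_Tku)|\asymp\delta_T^{1/2}T^{-2},\qquad\mathcal J(a_TkXu)\ll\delta_T^{1/2}T^{|X|-2}.\tag{8}$$

Fix a bump function $\alpha\ge0$ on $ZN_H\backslash H(\mathbb R)$, supported in the image of $\mathcal U$. Choose $v$ with $W_v(h)=\alpha(a_T^{-1}h)\overline{\mathcal J(hu)}$ on $H$. The support has measure $\asymp\delta_T^{-1}$, so the integral in the lemma is $\asymp T^{-4}$.

We claim that $\mathcal S(v)\ll T^{-4}$. To prove this we convert derivatives along $G$ into derivatives along $H$.

Let $\ell(v')=W_{v'}(1)$. Filter $U(\mathfrak g)$ by $\deg E_{ij}=1+i-j$; the associated graded algebra is commutative. The right ideal $\{X:\ell\circ X=0\}$ contains $X-d\bar\psi(X)$ for every $X\in\mathfrak n$. Modulo these elements, the associated graded is the positively graded polynomial ring in the $E_{ij}$ with $i\ge j$.

Up to additive constants, the ideal also contains $E_{11}$ and the three Casimir elements of the lower $\mathfrak{gl}_3$. The linear parts of their symbols are non-zero multiples of
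$$E_{11},\qquad E_{22}+E_{33}+E_{44},\qquad E_{32}+E_{43},\qquad E_{42}.$$
These extend to a basis of the lower triangular matrices by the following elements of $\mathrm{Lie}\,H$:
$$E_{11}-E_{44},\quad E_{22}-E_{33},\quad E_{21}-E_{43},\quad E_{32},\quad E_{31}+E_{42},\quad E_{41}.$$
By induction on the degree, every word $X$ therefore satisfies $\ell\circ X=\sum c_{X'}\,\ell\circ X'$. Here the $X'$ are words in these six elements, with $\deg X'\le\deg X$, and the $c_{X'}$ are fixed.

In particular, $W_{Xv}|_H$ is supported in the support of $W_v|_H$. Since $T^{-|X|}\mathrm{Ad}(a_T)X=T^{-\deg X}X$, we also have, for every $v'$,
$$T^{-|X|}|W_{Xv'}(a_T)|\ll\sum_{X'}T^{-|X'|}|W_{X'v'}(a_T)|.$$
Take $v'=kv$ and use (8). This gives $T^{-|X|}W_{Xv}\ll\delta_T^{1/2}T^{-2}$ on $a_T\mathcal U$. The claim now follows from (6).

The flag variety of $H$ has dimension 4. So the maximal compact subgroup contains $\gg T^4$ elements $k_i$ for which the vectors $k_iu$ have disjoint supports. The pairs $(k_iu,k_iv)$ prove the lemma. ∎

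### 3.5. The restriction bound

Let $(v_i)$ be the $\mathcal S$-orthonormal sequence obtained by Gram–Schmidt from a sequence dense in the smooth vectors of $I_\infty$. Every continuous functional $\ell$ then satisfies
$$\sum_i|\ell(v_i)|^2=\sup_{v\ne0}|\ell(v)|^2/\mathcal S(v).\tag{9}$$
Put $\mathcal K(g)=\sum_i|E(v_i)(g)|^2$.

**Proposition 10.** $\int_{[H]}\mathcal K\ll T^{6+\epsilon}$.

*Proof.* A Siegel set for $H$ consists of points $x=nak$, with $n,k$ in compact sets and $a=\mathrm{diag}(Y,Y',1/Y',1/Y)$, where $1\ll Y'\ll Y$. Let $A_1$ be the set of real diagonal matrices with entries in $[\frac12,2]$. Put
$$\mathfrak S=Z(\mathbb A)N(\mathbb A)\,aA_1\,\mathrm O(4)\,H(\hat{\mathbb Z})\mathbf K'.$$
Integrals over $\mathfrak S$ are taken modulo $Z(\mathbb A)N(\mathbb Q)$.

On a real unitary principal series, let $\Delta\ge0$ be the Laplacian of the maximal compact subgroup. Put $\mathcal N(v)=\langle(1+\Delta/T^2)^Cv,v\rangle$ for a large constant $C$. We shall show that, for every small $\delta>0$,
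$$\int_{\mathfrak S}|E(v)|^2\ll Y^{-2-\delta}\,T^{O(\delta)}\mathcal N(v).\tag{10}$$

*Step 1: (10) implies the proposition.* Let $\mu_j$ be the eigenvalues of $\Delta$ on $I_\infty$. Apply (9) to the inner product with each eigenvector, and use Weyl's law on the six-dimensional group $\mathrm O(4)$. For $d$ large this gives
$$\sum_i\mathcal N(v_i)\ll\sum_j(1+\mu_j/T^2)^{C-d}\ll T^6.$$

By (9), $\mathcal K(xg)\asymp\mathcal K(x)$ for $g\in\Omega\mathbf K'$, where $\Omega\subset G(\mathbb R)$ is any fixed compact set. Conjugation by $a^{-1}$ is bounded on $N(\mathbb R)$. So, for suitable $\Omega$, these points $xg$ fill a subset of $\mathfrak S$ of measure $\gg\delta_B(a)^{-1}$. Hence (10) gives
$$\mathcal K(x)\ll\delta_B(a)Y^{-2-\delta}T^{6+O(\delta)}.$$
The measure on the Siegel set is $\delta_{B_H}(a)^{-1}d^\times Y\,d^\times Y'$, and $\delta_B(a)/\delta_{B_H}(a)=Y^2$. Integrating proves the proposition.

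*Step 2: two Rankin–Selberg bounds.* Let $e_y$ be a Borel Eisenstein series on $\mathrm{GL}_k$, with fixed unitary inducing data, fixed finite vector and archimedean vector $y$. Let $\mathcal W_y$ be its Whittaker function. Then
$$\int_{N_{k-1}(\mathbb A)\backslash \mathrm{GL}_{k-1}(\mathbb A)}|\mathcal W_y(\mathrm{diag}(b,1))|^2|\det b|^\delta\,db\ll T^{O(\delta)}\mathcal N(y).\tag{11}$$
Indeed, the integral factorises, and the finite places give a convergent Rankin–Selberg Euler product at $1+\delta$. At infinity, use $|\det b|^\delta\le T^{2C\delta}(1+T^{-2C}|\det b|)$. The first term is handled by (K1). The second gives a continuous Hermitian form, which is bounded by a fixed Sobolev norm.

For $k=2$, let $\mathrm{ht}$ be the usual invariant height. Parseval's identity on a Siegel set gives
$$\int_{\mathrm{PGL}_2(\mathbb Q)\backslash\mathrm{PGL}_2(\mathbb A)}|e_y|^2\,\mathrm{ht}^{-\delta/2}\ll T^{O(\delta)}\mathcal N(y).\tag{12}$$
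Here (11) controls the non-constant terms, and unitarity of the intertwining operator controls the constant term.

*Step 3: reduction.* Write $E=E(v)$, and write $E_{31},E_{13},\dots$ for its constant terms. Let $\|\cdot\|$ be the $L^2(\mathfrak S)$ norm.

Averaging $E-E_{31}$ over the unipotent radical of $P_{13}$ gives $E_{13}-E_{121}$. By (7) this equals $E_{13}$ on $\mathfrak S$. So $\|E_{13}\|\le\|E-E_{31}\|$, and therefore
$$\|E\|\le\|E-E_{13}\|+\|E-E_{31}\|.$$
The involution $g\mapsto J^{-1}\,{}^tg^{-1}J$ preserves $\mathfrak S$ and (7), and it exchanges $P_{13}$ and $P_{31}$. So it suffices to prove (10) for $E-E_{31}$.

*Step 4: Fourier expansion.* Expanding along successive columns gives
$$E(g)-E_{31}(g)=\sum_{k=2}^4\ \sum_{\gamma\in R_k(\mathbb Q)\backslash\mathcal P_4(\mathbb Q)}W_k(\gamma g),\qquad R_k=\begin{pmatrix}\mathrm{GL}_{4-k}&*\\0&N_k\end{pmatrix}.$$
Here $W_k$ is the Whittaker coefficient, in the lower $k\times k$ block, of the constant term of type $(4-k,k)$.

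Let $b_1(g),\dots,b_4(g)$ be the idelic absolute values of the diagonal Iwasawa coordinates, scaled to have product 1. Put $D_k=b_{5-k}\cdots b_4/b_4^k$.

Let $g\in\mathfrak S$ and $\gamma\in\mathcal P_4(\mathbb Q)$. Then $b_4(\gamma g)=b_4(g)\asymp1/Y$. Also $b_1(\gamma g)\ll Y$, because $1/b_1(\gamma g)$ is the height of $g^{-1}$ applied to a non-zero rational vector. Consequently, at $\gamma g$,
$$D_4=b_4^{-4}\gg Y^2,\qquad D_3=(b_1b_4^3)^{-1}\gg Y^2.$$

For $k=2$ there are two cases.

- If $\gamma_{31}=0$, the coset has a representative $m(\gamma')$ with $\gamma'\in \mathrm{SL}_2(\mathbb Q)$. Since $m(\gamma')NH=NH$, (7) gives $W_2(\gamma g)=0$.
- If $\gamma_{31}\ne0$, then $b_3(\gamma g)\ge b_1(g)\asymp Y$, and so $D_2(\gamma g)\gg Y^2$.

Moreover $b_1/b_2=b_1^2b_4^2D_2\ll D_2$ at every $\gamma g$. So the upper $\mathrm{GL}_2$ block has $\mathrm{ht}\ll D_2$.

We may therefore multiply $W_k$ by the indicator of the set
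$$\mathcal R_k=\{b_4\asymp1/Y,\ \ D_k\gg Y^2,\ \text{ and }\mathrm{ht}\ll D_2\text{ if }k=2\}$$
without changing the sum on $\mathfrak S$. This set is left invariant under $R_k(\mathbb Q)$ and under the adelic unipotent radical of $R_k$.

The set $\mathfrak S$ lies in a fixed Siegel set for $G$. So, at the cost of a constant, we may extend the integral to $Z(\mathbb A)\mathcal P_4(\mathbb Q)\backslash G(\mathbb A)$. Applying Parseval along successive columns, the $k$-th term has squared norm
$$\ll\int_{Z(\mathbb A)R_k(\mathbb Q)\backslash\mathcal R_k}|W_k|^2.\tag{13}$$

*Step 5: estimating (13).* Let $P$ be the parabolic of type $(4-k,k)$. Modulo the centre and the unipotent radical, write $g=\mathrm{diag}(g_1,b,1)k'$. Here $g_1\in \mathrm{GL}_{4-k}$, $b\in N_{k-1}\backslash \mathrm{GL}_{k-1}$, and $k'$ lies in the maximal compact subgroup. Then $D_k=|\det b|$, and the measure is $\delta_P^{-1}|\det b|^{-1}dg_1\,db\,dk'$. For $k<4$ and given $b$, the condition $b_4\asymp1/Y$ confines $\log|\det g_1|$ to an interval of bounded length.

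By the constant term formula, $\delta_P^{-1/2}E_P$ is a finite sum of Eisenstein series on the Levi subgroup. Their inducing data are unitary, and their vectors are $(M_wv)(k')$. The intertwining operators $M_w$ are unitary and commute with $\Delta$. Hence $\int\mathcal N((M_wv)(k'))\,dk'\ll\mathcal N(v)$.

On $\mathcal R_k$ we have $|\det b|^{-1}\ll Y^{-2-\delta}|\det b|^{\delta}$. For $k=2$ this holds with an extra factor $\mathrm{ht}(g_1)^{-\delta/2}$ on the right. Apply (11) when $k=3,4$. When $k=2$, apply the tensor product of the inequalities (11) and (12), enlarging $C$. This bounds (13) by the right side of (10). ∎

### 3.6. Proof of Theorem 3

As $\Pi$ and $u$ vary, the forms $\varphi_u$ supplied by Lemma 9 are orthonormal. By (9), Bessel's inequality and Proposition 10,
$$\sum_\Pi\sum_u\sup_v\frac{|\int_{[H]}\varphi_uE(v)|^2}{\mathcal S(v)}=\sum_i\sum_{\Pi,u}\Big|\int_{[H]}\varphi_uE(v_i)\Big|^2\le\int_{[H]}\mathcal K\ll T^{6+\epsilon}.$$
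Put $\mathcal L_\Pi(z)=\prod_i|L(\frac12+z_i,\Pi)|^2$. The set $\mathcal F(T)$ is stable under twisting by $\chi$. So Lemmas 7–9 give, for all $T\geq2$,
$$\sum_{\Pi\in\mathcal F(T)}\mathcal L_\Pi(z)\le C(z,\epsilon)T^{6+\epsilon}.\tag{14}$$
The least such constant $C(z,\epsilon)$ is measurable in $z$. It is finite whenever $z_i\ne\pm z_j$ for $i\ne j$.

It remains to pass to $z=0$. Remove the slit $i[r,1)$ from the unit disc, and consider harmonic measure seen from $0$. For small $r$, the unit circle has mass at most $\epsilon$. Let $\varpi$ be the part of the measure on the slit, normalised to have mass one. It has no atoms. Hence $C(z,\epsilon)$ is bounded on a set $\mathcal V$ of $\varpi^3$-measure at least $1-\epsilon$.

On the disc, $\log|L(\frac12+s,\Pi)|$ is subharmonic and at most $O(\log T)$. With Jensen's inequality this gives
$$6\log|L(\tfrac12,\Pi)|\le\int_{\mathcal V}\log(1+\mathcal L_\Pi)\,d\varpi^3+O(\epsilon\log T)\le\log\Big(1+\int_{\mathcal V}\mathcal L_\Pi\,d\varpi^3\Big)+O(\epsilon\log T).$$
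Exponentiate, sum over the $O(T^2)$ representations $\Pi$, and apply (14). ∎

## 4. Proofs of Theorems 1 and 2

Let $r(f)$ be the number of $f'\in\mathcal B_D$ with $\Pi_{f'}\cong\Pi_f$. Any such $f'$ has $t_{f'}=t_f$. At each $p\nmid q$, the multisets $\{\alpha^{\pm1},\alpha^{\pm3}\}$ and $\{\alpha'^{\pm1},\alpha'^{\pm3}\}$ agree. Hence
$$\alpha'=\alpha^{\pm1},\qquad\text{or}\qquad\alpha'=\alpha^{\pm3}\ \text{ with }\ \alpha^8=1\text{ or }\alpha^{10}=1.\tag{15}$$

**Lemma 11.** *If $t_f\asymp T$, then $r(f)\ll T^{3/5+\epsilon}$.*

*Proof.* The value $\lambda_f(p^3)$ is constant on the fibre of $f$. If it is sufficiently small, then $\alpha$ is close to an eighth root of unity other than $\pm1$. In that case $|\lambda_f(p^2)|\gg1$, and $\lambda_f(p^2)$ is constant on the fibre by (15).

So for each $p\nmid q$ there are $j_p\in\{2,3\}$ and $|x_p|=1$ such that $x_p\lambda_{f'}(p^{j_p})$ is positive and $\gg1$ throughout the fibre.

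Take $\phi_0$ centred at $t_f$, with $M=T^\eta$. By Lemma 4 and Weil's bound, the Kloosterman term in (3) is $\lll(mn)^{1/4}$ for $m,n\le T^2$. Apply (3) to $|\sum_{p\le X}x_p\lambda_{f'}(p^{j_p})|^2$ and use positivity. This gives
$$r(f)X^2\lll TX+X^{7/2}.$$
Take $X=T^{2/5}$. ∎

**Proof of Theorem 1.** Let $D$ be the discriminant of $K$. There are $O(T)$ dihedral forms in $\mathcal B_D$ with $t_f\asymp T$. For each of them, $L_f$ is a product of two degree two $L$-functions, so $L_f(\frac12)\ll T^{1-\delta_0}$ for a fixed $\delta_0>0$ [MV]. For small $\eta$, Proposition 6 therefore gives
$$\sum_{\substack{T/2\le t_f\le2T\\ f\text{ non-dihedral}}}|L_f(\tfrac12)|\gg T^{2-2\eta}.$$
By Theorem 3 and Lemma 11, the sum of the sixth powers is $\ll T^{33/5+\epsilon}$. By Hölder's inequality, the number $R$ of non-zero terms satisfies $T^{12}\lll R^5T^{33/5+\epsilon}$. Since $\eta$ is arbitrary, $R\gg T^{27/25-\epsilon}$.

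For each such $f$, let $\pi$ be the base change of $\pi_f$ to $K$. It is cuspidal, because $f$ is non-dihedral. Since $\chi$ is trivial on norms from $K$, the representation $\pi$ has trivial central character and is spherical at every place. Its Laplace eigenvalue is $1+4t_f^2$. Moreover,
$$L(\tfrac12,\mathrm{sym}^3\pi)=L(\tfrac12,\Pi_f)L(\tfrac12,\Pi_f\otimes\chi)=|L_f(\tfrac12)|^2\ne0.$$
The map $f\mapsto\pi$ is at most two-to-one. Replacing $T$ by $T/2$ finishes the proof. ∎

**Proof of Theorem 2.** Let $D=1$. Then no form is dihedral, and $L_f(\frac12)\ge0$ by [LR]. With $M=T^{1-\eta}$, let $\mathbb P$ be the probability measure on $\mathcal B_1$ proportional to $w_f\phi_0(t_f)L_f(\frac12)$.

Put
$$\mathcal E=[-\tfrac1{100},\tfrac1{100}]\cup\{\alpha+\alpha^{-1}:\alpha^8=1\text{ or }\alpha^{10}=1\}.$$
Fix a real polynomial $F$ such that $F\ge1$ on $\mathcal E$ and the Sato–Tate mean of $F^2$ is less than $1/5$. Let $X=T^{1/k}$, where the fixed integer $k$ is so large that $X^{2\deg F}\le T^\eta$.

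For a prime $p\in(X/2,X]$, expand $F(\lambda_f(p))^2$ in the $\lambda_f(p^j)$. The coefficient of $\lambda_f(1)$ is the Sato–Tate mean, and $g(p^j)\ll p^{-1/2}$ for $j\ge1$. So Proposition 6 gives $\mathbb P(\lambda_f(p)\in\mathcal E)\le1/4$.

Call $f$ *good* if $\lambda_f(p)\notin\mathcal E$ for at least half of these primes. By Markov's inequality, the good forms have probability at least $1/2$. Hence
$$\sum_{\substack{t_f\le2T\\ f\text{ good}}}L_f(\tfrac12)\gg T^{2-2\eta}.$$

Let $f$ be good. Put $a_n=\lambda_f(n)$ if $n$ is a product of $2k$ distinct primes $p\in(X/2,X]$ with $\lambda_f(p)\notin\mathcal E$, and $a_n=0$ otherwise. This sequence is supported on $n\le T^2$, and $\|a\|^2\gg T^{2-\epsilon}$. By (15), $\sum a_n\lambda_{f'}(n)=\|a\|^2$ for every $f'$ in the fibre of $f$. The spectral large sieve [DI] states that
$$\sum_{t_{f'}\le2T}\Big|\sum_{n\le T^2}a_n\lambda_{f'}(n)\Big|^2\ll T^{2+\epsilon}\|a\|^2.$$
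Therefore $r(f)\ll T^{2\epsilon}$.

Theorem 3 now bounds the sixth moment over the good forms by $T^{6+3\epsilon}$. By Hölder's inequality, the number $R$ of non-zero central values satisfies $T^{12}\lll R^5T^{6+3\epsilon}$. Since $\eta$ and $\epsilon$ are arbitrary, the theorem follows. ∎
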